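\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.6cm,right=2.6cm,top=2.7cm,bottom=2.7cm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Everywhere singular solutions]{Everywhere singular solutions of the Keller-Segel and Gelfand equations in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

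\begin{abstract}
We study the Keller-Segel equation $-\Delta v+v=\lambda e^v$ with Neumann boundary condition in an arbitrary smooth bounded domain of $\R^N$, $N\geq3$. We prove that singular solutions of finite energy exist if and only if $\lambda<1/e$. They can be chosen unbounded near every point of the domain while belonging to $W^{1,q}$ for all $q<3$, and the $L^1$ limits of such solutions are exactly the supersolutions. The exponent $3$ is optimal in every dimension. The existence result also holds for the Gelfand problem $-\Delta v=\lambda e^v$, for every $\lambda$ below the extremal parameter. In particular, in a star-shaped domain and for small $\lambda$, this problem has exactly one solution in $W^{1,3}_0$ and infinitely many in $\bigcap_{q<3}W^{1,q}_0$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the singular solutions of the Keller-Segel equation
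\begin{equation}\label{KS}
-\Delta v+v=\lambda e^v\quad\text{in }\Omega,\qquad \partial_\nu v=0\quad\text{on }\partial\Omega ,
\end{equation}
where $\lambda>0$ and $\Omega\subset\R^N$, $N\geq3$, is a smooth bounded domain. No symmetry is assumed. We ask for which $\Omega$ and $\lambda$ such solutions exist, and how singular they can be.

Equation \eqref{KS} comes from the chemotaxis model of Keller and Segel \cite{KS},
\[
u_t=\Delta u-\nabla\cdot(u\nabla v),\qquad v_t=\Delta v-v+u ,
\]
in which cells of density $u$ move up the gradient of a chemical $v$ that they produce. At equilibrium $\ln u-v$ is constant, so $u=\lambda e^v$. The Dirichlet counterpart of \eqref{KS} is the Gelfand problem
\begin{equation}\label{Gel}
-\Delta v=\lambda e^v\quad\text{in }\Omega,\qquad v=0\quad\text{on }\partial\Omega .
\end{equation}
By a \emph{weak solution} of \eqref{KS} (resp.\ \eqref{Gel}) we mean a function $v\in H^1(\Omega)$ (resp.\ $H^1_0(\Omega)$) with $e^v\in L^1(\Omega)$ which satisfies the equation against all bounded test functions in the same space. Weak solutions are non-negative by the maximum principle. We denote by $\Sing(v)$ the set of points of $\overline\Omega$ near which $v$ is not essentially bounded. Outside this closed set, $v$ is smooth.

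Let us recall what is known. If $N=2$, weak solutions are smooth \cite{BM}. If $N\geq3$, the function $-2\ln|x|$ solves \eqref{Gel} in the unit ball for $\lambda=2(N-2)$, and it is the limit of the branch of regular solutions described by Joseph and Lundgren \cite{JL}. Brezis and V\'azquez \cite{BV} characterized the singular solutions of \eqref{Gel} which are extremal. Solutions with isolated singularities were constructed in special domains by Pacard \cite{Pa1}, in the three-dimensional ball by R\'eba\"\i{} \cite{Re}, and in small deformations of the ball by D\'avila and Dupaigne \cite{DD}. For \eqref{KS}, Bonheure, Casteras and F\"oldes \cite{BCF} proved that every ball carries singular radial solutions for a sequence of values of $\lambda$, and that these solutions govern the radial bifurcation branches. All these constructions are built on the radial profile, and they restrict both the domain and the parameter.

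Our first result settles the existence question for every domain and every $\lambda$. Integrating \eqref{KS} gives $\int_\Omega(\lambda e^v-v)=0$. Hence there is no weak solution if $\lambda>1/e$, and $v\equiv1$ is the only one if $\lambda=1/e$. For $\lambda<1/e$ we denote by $\underline u_\lambda<1$ the smaller constant solution.

\begin{thm}\label{thmKS}
Let $N\geq3$, $0<\lambda<1/e$, and let $\omega\subset\Omega$ be any non-empty open set, for instance $\omega=\Omega$. There is a sequence $(v_j)$ of weak solutions of \eqref{KS} such that
\[
\Sing(v_j)=\overline\omega
\]
and, for every $q\in(2,3)$,
\[
v_j\in W^{1,q}(\Omega)\cap W^{2,q/2}(\Omega),\qquad e^{v_j}\in L^{q/2}(\Omega),\qquad v_j\to\underline u_\lambda\ \text{ in } W^{1,q}(\Omega)\cap W^{2,q/2}(\Omega).
\]
\end{thm}

When $N=3$, these are the same Sobolev spaces as for the radial solutions of \cite{BCF}, which have a single singular point.

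The next theorem describes the closure of the whole solution set. Call $v\in L^1(\Omega)$ a \emph{supersolution} of \eqref{KS} if $e^v\in L^1(\Omega)$ and $\int_\Omega v(-\Delta\varphi+\varphi)\geq\lambda\int_\Omega e^v\varphi$ for all $0\leq\varphi\in C^2(\overline\Omega)$ with $\partial_\nu\varphi=0$.

\begin{thm}\label{thmh}
Let $N\geq3$ and $0<\lambda<1/e$. A function is an $L^1(\Omega)$ limit of weak solutions of \eqref{KS} if and only if it is a supersolution. The approximating solutions can be chosen with singular set $\overline\Omega$ and in $W^{1,q}(\Omega)\cap W^{2,q/2}(\Omega)$ for all $q\in(2,3)$.
\end{thm}

We turn to \eqref{Gel}. There is $\lambda^*\in(0,\infty)$ such that for $\lambda<\lambda^*$ this problem has a minimal solution $\underline v_\lambda$, which is smooth and non-degenerate \cite{CR}. There is at most one weak solution for $\lambda=\lambda^*$ \cite{Ma} and none for $\lambda>\lambda^*$ \cite{BCMR}. The range of $\lambda$ in the following statement is therefore optimal.

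\begin{thm}\label{thmGel}
Let $N\geq3$ and $0<\lambda<\lambda^*$. Then the conclusion of Theorem \ref{thmKS} holds for \eqref{Gel}, with $\underline v_\lambda$ in place of $\underline u_\lambda$.
\end{thm}

These results should be compared with the regularity theory of weak solutions of $-\Delta v=e^v$ that are \emph{stationary}, that is, critical for variations of the domain. Such solutions are smooth outside a closed $\cH^{N-2}$-null set. This is due to Da Lio \cite{DL} and Da Lio and Hyder \cite{DLH} for $N=3$, and to Fu, Wang, Wang and Wu \cite{FWWW} for all $N$. Theorem \ref{thmGel} shows that no partial regularity survives without stationarity. It is thus the analogue of Rivi\`ere's theorem on everywhere discontinuous harmonic maps \cite{Ri}. For $-\Delta v=v^p$ with $p$ equal or close to $N/(N-2)$, solutions with arbitrary closed singular sets were found in \cite{Pa2,CL}, but they have infinite energy. We know of no earlier example of a nowhere bounded solution for the exponential nonlinearity.

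Our last result shows that the restriction $q<3$ is sharp in every dimension.

\begin{thm}\label{thmrig}
Let $N\geq3$.
\begin{itemize}
\item[(i)] If $v\in W^{1,3}(\Omega)$ is a weak solution of \eqref{KS} or \eqref{Gel}, then $\cH^{N-3}(\Sing(v)\cap\Omega)=0$.
\item[(ii)] If $\Omega$ is star-shaped and $\lambda$ is small, then $\underline v_\lambda$ is the only weak solution of \eqref{Gel} in $W^{1,3}(\Omega)$.
\end{itemize}
\end{thm}

This is the easy half of the picture. We observe that $W^{1,3}$ is enough to justify the Pohozaev computation, and then follow \cite{FWWW} for (i) and the classical uniqueness argument, see \cite{Sc}, for (ii). Part (i) is the only place where the preprint \cite{FWWW} is used.

We now explain the construction informally. As in the iteration of Nash \cite{Na} and its descendants in fluid dynamics \cite{DS}, we start from a strict supersolution and remove its defect step by step. The defect is first collected into small point masses. Each mass $m$ is then replaced by a small cloud of density $\lambda e^v$ that is almost in equilibrium.

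No smooth cloud of finite mass is in equilibrium when $N\geq3$. In $\R^3$, however, a thin needle whose cross-sections are planar Liouville bubbles is almost a solution: the forces that prevent its collapse act only at its two conical tips. Needles play here the role of the dipoles of \cite{Ri}. A single needle of mass $m$ has thickness $m^2$ and contributes about $m^{5-2q}$ to $\int|\nabla v|^q$, which is small only for $q<5/2$. To reach the exponent $3$ we arrange many needles like the spokes of a wheel. Their common potential thickens each of them, and the contribution drops to $m^{3-q-o(1)}$. The symmetry of the wheel cancels the transversal forces, so that the approximation can be improved to any order. Refinements of this kind are familiar from concentration problems \cite{MM}, and Liouville bubbles along sets of codimension two appear for \eqref{KS} in \cite{AP}.

The second point is to use very few masses. By the Carath\'eodory-Tchakaloff argument for quadrature formulas \cite{Tc}, about $(\ln k)^N$ masses per cell suffice to divide the defect by $k$. The gain therefore beats the growth in the number of cells, for every $q<3$. The singularities obtained in the limit are not isolated, and we do not address the existence of solutions with isolated singularities in general domains.

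Section \ref{secblock} contains the construction of the wheel in $\R^3$, and Section \ref{secdim} carries it over to $\R^N$. One step of the iteration is performed in Section \ref{secstep}. Theorems \ref{thmKS}--\ref{thmGel} are proved in Section \ref{secconv} and Theorem \ref{thmrig} in Section \ref{secrig}. Throughout, $\Gamma_N=c_N|x|^{2-N}$ is the fundamental solution of $-\Delta$. We write $X\lesssim Y$ for $X\leq CY$, and $X\asymp Y$ for $X\lesssim Y\lesssim X$.

\section{Construction of an approximate solution in the whole space}\label{secblock}

In this section we work in $\R^3$. We look for a density $g$ of mass one whose potential $\phi$ almost satisfies $g=\mu^2e^\phi$, where $\mu$ is small. In the following statement, $J$ is an excess of density located at the tips of the needles, and $\varrho$ is the length scale on which $g$ varies.

\begin{prop}\label{block}
For every sufficiently small $\mu>0$ there are $g\in C_c^\infty(B_1)$, a Lipschitz function $J$ with $0\leq J\leq g$, and a $1$-Lipschitz function $\varrho:\R^3\to(0,1]$ such that, with $\phi=\Gamma_3*g$,
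\begin{gather}
\Big|\int g-1\Big|\leq|\ln\mu|^{-2},\qquad |\ln\mu|\leq\sup_{B_1}\phi=\sup_{\R^3}\phi\leq|\ln\mu|^2,\label{B1}\\
|g-J-\mu^2e^\phi|\leq\mu^2(g+8),\qquad g\leq e^\phi,\label{B2}\\
\varrho\,\big(|\cdot|^{-2}*g\big)\leq1,\quad \varrho^2g\leq1,\quad \varrho|\nabla g|\leq g+\mu^2,\quad \varrho^2J\leq\mu^4,\quad\varrho|\nabla J|\leq\mu^2g.\label{B3}
\end{gather}
Moreover, for all $q\in(2,3)$ and $\gamma>0$ there is $C_{q,\gamma}$, independent of $\mu$, such that
\begin{equation}\label{B4}
\int_{B_{20}}\varrho^{-q}\leq C_{q,\gamma}\,\mu^{-\gamma}.
\end{equation}
\end{prop}

We fix an integer $b\geq20$, which will be sent to infinity at the very end. Until then, constants may depend on $b$, and $\mu$ is small depending on $b$. Set
\[
n=\lfloor\mu^{-2/(b+6)}\rfloor,\qquad\delta=n^{-4},\qquad R=\frac{2n}{\pi b},\qquad e^A=\Big(\frac{\mu}{8\pi n}\Big)^2\asymp\delta^2n^{-b}.
\]
The needles are the unit segments
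\[
S_j=\big\{t(\cos\tfrac{2\pi j}n,\sin\tfrac{2\pi j}n,0):R\leq t\leq R+1\big\},\qquad -n/2<j\leq n/2 .
\]
Let $S\subset B_n$ be their union and $Z$ the set of their $2n$ endpoints. A function is called \emph{symmetric} if it is invariant under all isometries preserving $S$. We use the weights
\[
d=\min\{1,\dist(\cdot,Z)\},\qquad s=\min\{1,\dist(\cdot,S)\}+\delta d,\qquad\text{so that }\ \delta d\leq s\leq2d .
\]
Near $S_0$ we use the coordinates $z=x_1-R$ and $y=(x_2,x_3)$. Symmetric functions are even in $y$. With $w=z(1-z)$, define the spindle
\[
\cC=\{0<z<1,\ |y|<w/b\}.
\]
In $\cC$ one has $d\asymp w$ and $s\asymp|y|+\delta w$. The $n$ rotated copies of $\cC$ are disjoint, and objects defined in $\cC$ are extended to them by symmetry. Let $\vartheta\in[0,1]$ be a fixed smooth function of $b|y|/w$, equal to $1$ for $|y|\leq w/(4b)$ and to $0$ for $|y|\geq w/(2b)$, extended by zero outside the spindles. Note that
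\begin{equation}\label{sd}
s\asymp d\qquad\text{on the closure of }\{\vartheta\neq1\}.
\end{equation}

For a positive weight $a$, we write $f=\cO(a)$ if $f$ is symmetric, smooth on $\R^3\setminus Z$, and for all $i,\beta$
\[
|\partial_z^i\partial_y^\beta f|\leq C_{i,\beta}\,a\,d^{-i}s^{-|\beta|}\ \text{ in }\cC,\qquad|\partial^\beta f|\leq C_\beta\,a\,d^{-|\beta|}\ \text{ outside the spindles},
\]
with constants independent of $\mu$. Thus $\vartheta=\cO(1)$ and $\cO(a)\cO(a')=\cO(aa')$.

We first define a rough approximation. Let $P=\sum_jP_j$, where $P_j$ is the Newtonian potential of $8\pi$ times the length measure on $S_j$. Explicitly,
\begin{equation}\label{P0}
P_0=2\ln\frac{\big(z+\sqrt{z^2+|y|^2}\big)\big(1-z+\sqrt{(1-z)^2+|y|^2}\big)}{|y|^2}.
\end{equation}
Let $x$ lie in the sector $|\arg(x_1+ix_2)|\leq\pi/n$, which contains $\cC$, and let $j\neq0$. Then
\[
\dist(x,S_j)\geq R\sin\min\{(2|j|-1)\pi/n,\pi/2\}\gtrsim|j| ,
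\]
so that $P_j(x)\leq b/(2|j|-1)+C/n$. If moreover $\dist(x,S_0)\leq1$, then $P_j(x)\geq2/(4|j|/b+2)$. Hence, in the sector, all derivatives of positive order of $\sum_{j\neq0}P_j$ are bounded, and
\begin{equation}\label{sumP}
\sum_{j\neq0}P_j\leq b\ln n+C,\qquad \sum_{j\neq0}P_j\geq b\ln n-C\quad\text{if }\dist(x,S_0)\leq1 .
\end{equation}
In $\cC$ we define $\eps(z)>0$ and $p(y,z)$ by
\[
A+P=-4\ln|y|+\ln\big(8\eps(z)^2\big)+p(y,z),\qquad p(0,z)=0 .
\]
By \eqref{P0} and \eqref{sumP} we have $\eps\asymp\delta w$, $|\partial_z^i\eps|\lesssim\eps w^{-i}$ and $|\partial^\beta p|\lesssim w^{-|\beta|}$. Since $p$ is even in $y$, it follows that $p=\cO(s^2d^{-2})$ in $\cC$.

Fix a smooth radial $\chi_0\in[0,1]$, equal to $1$ on $B_{1/4}$ and supported in $B_{1/2}$. Let $\chi(x)=\chi_0(x/(8\pi n))$ and $B=B_{4\pi n}$. We set
\[
U_0=A+P-2\vartheta\ln\Big(1+\frac{\eps^2}{|y|^2}\Big),\qquad V=\chi e^{U_0},\qquad V_0=\frac{8\eps^2}{(\eps^2+|y|^2)^2}\ \text{ in }\cC .
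\]
Where $\vartheta=1$ we have $U_0=\ln V_0+p$ and, as $P$ and $\ln|y|$ are harmonic off the axis,
\[
-\Delta U_0=2\Delta\ln(\eps^2+|y|^2)=V_0+2\partial_z^2\ln(\eps^2+|y|^2)=V_0+\cO(\delta^2s^{-2}).
\]
Where $\vartheta\neq1$, \eqref{sd}--\eqref{sumP} show that $\Delta U_0$, $e^{U_0}$ and $V_0$ are $\cO(\delta^2d^{-2})$. Therefore
\begin{equation}\label{V}
V=\cO(\delta^2d^2s^{-4}),\qquad V-V_0=\cO(\delta^2s^{-2})\text{ in }\cC,\qquad E_0:=-\Delta U_0-V=\cO(\delta^2s^{-2}),
\end{equation}
and $E_0$ is supported in $B$. The same formulas give
\begin{equation}\label{U0}
|\nabla U_0|\lesssim s^{-1},\qquad V\gtrsim\delta^2d^{-2}\ \text{ where }d<1,\qquad U_0-A\leq1\ \text{ for }|x|\geq\pi n .
\end{equation}

To improve $U_0$ we need the linearized Liouville operator in the plane. Write $\langle Y\rangle=(1+|Y|^2)^{1/2}$.

\begin{lem}\label{plane}
There is a linear operator $\mathcal T$, defined on even functions $f\in C_c^\infty(\R^2)$ and commuting with orthogonal maps, such that $(-\Delta-8\langle Y\rangle^{-4})\mathcal Tf=f$. If $M\geq2$, $\supp f\subset B_M$ and $|\partial^\beta f|\lesssim\langle Y\rangle^{-2-|\beta|}$ for all $\beta$, then $|\partial^\beta\mathcal Tf|\lesssim(\ln M)^2\langle Y\rangle^{-|\beta|}$ in $B_M$ for all $\beta$.
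\end{lem}

\begin{proof}
Under stereographic projection the operator becomes $4\langle Y\rangle^{-4}(-\Delta_{S^2}-2)$. The kernel on $S^2$ is spanned by $Z_0=1-2\langle Y\rangle^{-2}$ and two functions that are odd in $Y$. The generalized Green function $\mathcal G$ of $-\Delta_{S^2}-2$ has a logarithmic singularity on the diagonal, so
\[
|\mathcal G(Y,Y')|\lesssim1+\big|\ln|Y-Y'|\big|+\ln\langle Y\rangle+\ln\langle Y'\rangle .
\]
Let $f_0=(-\Delta-8\langle Y\rangle^{-4})\ln\langle Y\rangle$. Then $|f_0|\lesssim\langle Y\rangle^{-3}$, and $\int f_0Z_0=-2\pi$ by Green's formula. With $a=-\frac1{2\pi}\int fZ_0$, the even function $f-af_0$ is orthogonal to the kernel, and we set
\[
\mathcal Tf=a\ln\langle Y\rangle+\int\mathcal G(Y,Y')(f-af_0)(Y')\,dY' .
\]
Under the stated assumptions $|a|\lesssim\ln M$, and $|\mathcal Tf|\lesssim(\ln M)^2$ in $B_{2M}$. Interior estimates on discs of radius $\langle Y\rangle/2$ give the bounds on the derivatives.
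\end{proof}

The next lemma inverts $\cL=-\Delta-V$ approximately, with a gain of a factor $n$.

\begin{lem}\label{linear}
Fix an integer $m\geq1$, and let $E=\cO(s^{-2})$ be supported in $B$. There is $\varphi=\cO(n^3)$, tending to zero at infinity, such that $\cL\varphi=E+E'+E''$ in $\R^3\setminus Z$, where $E'$ and $E''$ are supported in $B$ and
\[
E'=\cO(n^{-1}s^{-2}),\qquad\|E''\|_{L^1}\lesssim n^{-m}.
\]
\end{lem}

\begin{proof}
\textbf{Step 1.} \emph{The inner problem.} In $\cC$ put $Y=y/\eps(z)$. Then $s\asymp\eps\langle Y\rangle$, and $f=\cO(a)$ is equivalent there to the bounds $|\partial_z^i\partial_Y^\beta f|\lesssim a\,w^{-i}\langle Y\rangle^{-|\beta|}$ in the variables $(Y,z)$. For fixed $z$, the function $\eps^2\vartheta E$ is even in $Y$ and satisfies the assumptions of Lemma \ref{plane} with $M=C/\delta$. The same is true of $w^i\partial_z^i(\eps^2\vartheta E)$, and $\mathcal T$ commutes with $\partial_z$. Hence
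\[
\varphi_1:=\vartheta\,\mathcal T(\eps^2\vartheta E)=\cO(\ln^2n),\qquad(-\Delta_y-V_0)\varphi_1=E+\cO(d^{-2}\ln^2n).
\]
Here we used \eqref{sd} for the term $(1-\vartheta^2)E$ and for the terms containing derivatives of $\vartheta$. The terms $\partial_z^2\varphi_1$ and $(V-V_0)\varphi_1$ are also $\cO(d^{-2}\ln^2n)$, by \eqref{V} and $s\geq\delta d$. Thus
\[
E_1:=E-\cL\varphi_1=\cO(d^{-2}\ln^2n).
\]

\textbf{Step 2.} \emph{The outer problem.} Multiply $E_1$ by a cutoff function of class $\cO(1)$ that vanishes for $d\leq n^{-m-2}$ and equals $1$ for $d\geq2n^{-m-2}$. Call the result $E_2$, and let $E''=E_2-E_1$. Then $\|E''\|_{L^1}\lesssim n\cdot n^{-m-2}\ln^2n\lesssim n^{-m}$. Put $\varphi_2=\Gamma_3*E_2$. The region $\{d=1\}\cap B$ contributes at most $Cn^2\ln^2n$ to $|\varphi_2|$, and the neighborhood of each tip at most $C\ln^3n$. So $|\varphi_2|\lesssim n^3$. With $a(z)=\varphi_2(0,z)$, we claim that
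\begin{equation}\label{phi2}
\varphi_2=\cO(n^3),\qquad\varphi_2-\vartheta a=\cO(n^3s/d).
\end{equation}
Where $s\asymp d$, this follows from interior estimates on balls of radius $cd$. On balls of radius $cw$ centered in $\supp\vartheta$, we apply the gradient estimate for Poisson's equation successively to $\varphi_2,\partial_z\varphi_2,\dots$ and obtain
\[
|\partial_z^i\varphi_2|+w|\nabla\partial_z^i\varphi_2|\lesssim n^3w^{-i}\qquad\text{for all }i .
\]
This gives $|\partial_z^i\partial_y^\beta(\varphi_2-a)|\lesssim n^3w^{-i-1}s^{1-|\beta|}$ for $|\beta|\leq1$ and all $i$. Suppose that this bound holds for $|\beta|=l\geq1$ and all $i$. Differentiating $-\Delta_y\varphi_2=E_2+\partial_z^2\varphi_2$ we find $|\Delta_y\partial_z^i\partial_y^\beta\varphi_2|\lesssim n^3w^{-i-2}s^{-l}$. The planar gradient estimate on discs of radius $cs$ then gives the bound for $|\beta|=l+1$. This proves \eqref{phi2}. By \eqref{V},
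\[
\cL\varphi_2=E_2-V\varphi_2=E_2-\vartheta aV_0+\cO(n^3\delta^2ds^{-3})=E_2-\vartheta aV_0+\cO(n^3\delta s^{-2}).
\]

\textbf{Step 3.} \emph{Adjustment of the thickness.} We have $(-\Delta_y-V_0)\frac{-2\eps^2}{\eps^2+|y|^2}=V_0$. Hence the function
\[
\varphi_3=-\frac{2\vartheta a\eps^2}{\eps^2+|y|^2}=\cO(n^3\delta^2d^2s^{-2})
\]
satisfies $\cL\varphi_3=\vartheta aV_0+\cO(n^3\delta^2s^{-2})$, by \eqref{sd} and \eqref{V}. Since $n^3\delta=n^{-1}$, the sum $\varphi=\varphi_1+\varphi_2+\varphi_3$ has the required properties.
\end{proof}

\begin{lem}\label{allorders}
For every fixed $m\geq5$ there is $U=U_0+\cO(n^{-5})$ such that
\[
U=A+\Gamma_3*(\chi e^U+E),\qquad\|E\|_{L^1}\lesssim n^{-m},\qquad\int\chi e^U=8\pi n\big(1+O(n^{-5})\big).
\]
\end{lem}

\begin{proof}
We show by induction on $i\geq0$ that there is $\varphi=\cO(n^{-5})$, tending to zero at infinity, such that
\[
-\Delta(U_0+\varphi)-Ve^\varphi=E_i+E_i^*,\qquad E_i=\cO(n^{-8-i}s^{-2}),\qquad\|E_i^*\|_{L^1}\lesssim n^{-m},
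\]
with both errors supported in $B$. For $i=0$ this is \eqref{V}, with $\varphi=0$. Given $\varphi$, Lemma \ref{linear} provides $\tilde\varphi=\cO(n^{-5-i})$ such that $\cL\tilde\varphi=-E_i+\cO(n^{-9-i}s^{-2})$, up to an error of $L^1$ norm $O(n^{-m})$. When $\varphi$ is replaced by $\varphi+\tilde\varphi$, the only other new term is
\[
V\big(e^{\varphi+\tilde\varphi}-e^\varphi-\tilde\varphi\big)=\cO(s^{-2}\cdot n^{-5}\cdot n^{-5-i}).
\]
This completes the induction. We stop at $i=m$ and set $U=U_0+\varphi$, $E=E_m+E_m^*$. Since $\int_Bs^{-2}\lesssim n^3$, we get $\|E\|_{L^1}\lesssim n^{-m}$.

As $|\nabla U|\lesssim(\delta d)^{-1}$, the distribution $\Delta U$ has no part supported on $Z$. Since $U\to A$ at infinity, the representation formula follows. For the same reason $\int(V+E_0)$ equals the flux of $-\nabla P$ at infinity, which is $8\pi n$. Together with $\|E_0\|_{L^1}\lesssim n^{-5}$ and $\chi e^U=(1+O(n^{-5}))V$, this gives the last assertion.
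\end{proof}

\begin{proof}[Proof of Proposition \ref{block}]
Let $h=\mu^{2b}$. We choose $m=m(b)$ so large that $n^{-m}\leq\mu^3h$, and we rescale the function $U$ of Lemma \ref{allorders}:
\[
\tilde\phi(\zeta)=U(8\pi n\zeta)-A,\qquad\tilde g=\chi_0\,\mu^2e^{\tilde\phi},\qquad D(\zeta)=\min\{1,\dist(\zeta,Z/(8\pi n))\}.
\]
Then $\tilde\phi=\Gamma_3*(\tilde g+\tilde E)$ with $\|\tilde E\|_{L^1}\lesssim\mu^3h$, and $\int\tilde g=1+O(n^{-5})$. From \eqref{V} and \eqref{U0},
\begin{equation}\label{resc}
|\nabla\tilde\phi|\lesssim n^5D^{-1},\qquad\tilde g\lesssim n^{10}D^{-2},\qquad\tilde g\gtrsim n^{-8}D^{-2}\ \text{ if }D\leq n^{-2},\qquad\tilde\phi\leq\tfrac32\ \text{ if }|\zeta|\geq\tfrac18 .
\end{equation}
Let $\eta_h$ be a standard mollifier supported in $B_h$, and define $g=\tilde g*\eta_h$. Since $\Gamma_3*\eta_h\lesssim1/h$, we have $\phi=\tilde\phi*\eta_h+O(\mu^3)$. Put $D_h=D+h$. By \eqref{resc}, and by summing over the $2n$ tips,
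\begin{equation}\label{gup}
g\lesssim n^{10}D_h^{-2},\qquad|\nabla\phi|\leq|\cdot|^{-2}*g\lesssim n^{11}D_h^{-1}.
\end{equation}
We compare $g$ with $\mu^2e^\phi$ in three regions.
\begin{itemize}
\item If $|\zeta|\geq1/5$, both lie between $0$ and $8\mu^2$.
\item If $|\zeta|\leq1/5$ and $D\geq h^{1/2}$, the oscillation of $\tilde\phi$ on $B_h(\zeta)$ is at most $Cn^5h^{1/2}\leq\mu^3$. Hence $g=(1+O(\mu^3))\mu^2e^\phi$.
\item If $D\leq2h^{1/2}$, Jensen's inequality and \eqref{resc} give
\begin{equation}\label{jensen}
(1+C\mu^3)\,g\geq\mu^2e^\phi\gtrsim n^{-8}D_h^{-2}\gtrsim n^{-18}g .
\end{equation}
\end{itemize}
We also have
\begin{equation}\label{gradg}
|\nabla g|\lesssim n^{18}(g+\mu^2)D_h^{-1}.
\end{equation}
For $D\geq2h$ this follows from the first bound in \eqref{resc}. For $D\leq2h$ it follows from $|\nabla g|\leq\tilde g*|\nabla\eta_h|\lesssim n^{10}h^{-3}$ and \eqref{jensen}. Now define
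\[
J=\min\big\{1,(2-h^{-1/2}D)_+\big\}\,(g-\mu^2e^\phi)_+,\qquad\varrho=n^{-19}\big(\mu^2D_h+(D-2h^{1/2})_+\big).
\]
The three cases above give \eqref{B2}. For its second inequality, note that $n^{18}\mu^2\to0$ because $b\geq20$. By \eqref{B2} and \eqref{gup} we have $\phi\lesssim|\ln\mu|$, and \eqref{jensen} gives $\phi\geq|\ln\mu|$ at the tips. So \eqref{B1} holds for small $\mu$. Next, $\varrho\leq2n^{-19}D_h$ everywhere. On $\supp J$ we have $\varrho=n^{-19}\mu^2D_h$ and, by \eqref{gup}--\eqref{gradg}, $|\nabla J|\lesssim n^{18}g/D_h$. Thus \eqref{B3} follows from \eqref{gup} and \eqref{gradg} for small $\mu$. Finally, splitting the integral at $D=4h^{1/2}$ we obtain
\begin{equation}\label{rhoq}
\int_{B_{20}}\varrho^{-q}\leq C_q\,n^{58}\big(1+\mu^{-6}h^{(3-q)/2}\big)\leq C_q\,\mu^{-116/b}\big(1+\mu^{b(3-q)-6}\big),
\end{equation}
where $C_q$ does not depend on $b$.

We have found, for each $b\geq20$, a number $\mu_b>0$ such that \eqref{B1}--\eqref{B3} and \eqref{rhoq} hold for $\mu\leq\mu_b$. We may assume that $\mu_b$ decreases strictly to $0$. For $\mu\in(\mu_{b+1},\mu_b]$ we use the construction with parameter $b$. Then $b\to\infty$ as $\mu\to0$, and \eqref{rhoq} implies \eqref{B4}.
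\end{proof}

\section{Extension to higher dimensions}\label{secdim}

From now on, constants depend only on $N$ unless indicated by a subscript. We spread $g$ along a sphere of codimension three, allowing its size to vary along the sphere. Write $x=(x',x'')\in\R^{N-2}\times\R^2$. For $0<T\leq1/10$ set
\[
\Sigma=\{|x'|=T,\ x''=0\},\qquad\xi(x)=(|x'|-T,x'')\in\R^3,\qquad\Pi x=(Tx'/|x'|,0)\in\Sigma .
\]
Thus $|\xi|=\dist(x,\Sigma)$. We equip $\Sigma$ with the measure $\cH^{N-3}$. When $N=3$, it consists of two points. For every ball $B_\rho(x)$ and every $t>0$,
\begin{equation}\label{vol}
\cH^{N-3}(\Sigma\cap B_\rho(x))\lesssim\rho^{N-3},\qquad\big|B_\rho(x)\cap\{|\xi|<t\}\big|\lesssim t^3\rho^{N-3}.
\end{equation}

\begin{lem}\label{lift}
Let $0<\ell\leq T^2/10$, and let $L:\Sigma\to[\ell/2,2\ell]$ be $\ell$-Lipschitz. With $g,\phi,\varrho$ as in Proposition \ref{block}, define
\[
\zeta(x)=\xi(x)/L(\Pi x),\qquad G(x)=L(\Pi x)^{-2}g(\zeta(x))\qquad\text{for }|\xi|\leq8\ell,
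\]
and $G=0$ elsewhere. Then $\int G=(1+O(\ell/T))\int g\int_\Sigma L$, and $\Phi=\Gamma_N*G$ satisfies
\begin{align}
\Phi&=\big(1+O(\ell T^{-1}|\ln\ell|)\big)\,\phi(\zeta),&|\nabla\Phi|&\lesssim\big(\ell\varrho(\zeta)\big)^{-1}&&\text{if }|\xi|\leq4\ell,\label{near}\\
\Phi&\lesssim\ell|\xi|^{-1},&|\nabla\Phi|&\lesssim\ell|\xi|^{-2}&&\text{if }|\xi|\geq4\ell.\label{far}
\end{align}
\end{lem}

\begin{proof}
Describe a point $\hat x\in\supp G$ by $\hat p=\Pi\hat x$ and $\hat\zeta=\zeta(\hat x)$. The volume element is $(1+\hat\xi_1/T)^{N-3}d\hat\xi\,d\hat p$, so
\[
G(\hat x)\,d\hat x=(1+O(\ell/T))\,L(\hat p)\,g(\hat\zeta)\,d\hat\zeta\,d\hat p .
\]
This gives the mass. If $|\xi(x)|\geq4\ell$, then $|x-\hat x|\geq|x-\hat p|/2$, and \eqref{far} follows from \eqref{vol}.

Let $|\xi(x)|\leq4\ell$, and put $p=\Pi x$, $t=|p-\hat p|$ and $a=L(p)|\zeta-\hat\zeta|\leq6\ell$. Then $|\xi-\hat\xi|=a+O(\ell t)$, and therefore
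\[
|x-\hat x|^2=|\xi-\hat\xi|^2+(1+\xi_1/T)(1+\hat\xi_1/T)\,t^2=(1+O(\ell/T))(a^2+t^2).
\]
Moreover $L(\hat p)=L(p)(1+O(t))$. The integral of $c_N(a^2+|y|^2)^{(2-N)/2}$ over $y\in\R^{N-3}$ equals $1/(4\pi a)$. For $N\geq4$ and $t\leq T$, the distribution of $t$ on $\Sigma$ differs from that of $|y|$ on $\R^{N-3}$ by a factor $1+O(t^2/T^2)$. Using this and \eqref{vol}, we get
\[
\int_\Sigma\frac{c_N\,d\hat p}{(a^2+t^2)^{\frac{N-2}2}}=\frac1{4\pi a}+O\Big(\frac1T\Big),\qquad\int_\Sigma\frac{t\,d\hat p}{(a^2+t^2)^{\frac{N-2}2}}\lesssim|\ln a|,\qquad\int_\Sigma\frac{d\hat p}{(a^2+t^2)^{\frac{N-1}2}}\lesssim\frac1{a^2}.
\]
These formulas are obvious for $N=3$. The first two yield
\[
\Phi(x)=\int\frac{g(\hat\zeta)}{4\pi|\zeta-\hat\zeta|}\big(1+O(\ell/T+a|\ln a|)\big)\,d\hat\zeta ,
\]
and the third yields $|\nabla\Phi(x)|\lesssim\ell^{-1}(|\cdot|^{-2}*g)(\zeta)$. With \eqref{B3}, this proves \eqref{near}.
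\end{proof}

\section{Reduction of the defect}\label{secstep}

We treat both equations at once. Let $\omega\subset\R^N$ be open and bounded, let $\alpha\in\{0,1\}$, and write
\[
W=\lambda e^v,\qquad\cD(v)=-\Delta v+\alpha v-W .
\]
We consider triples $(v,F,r)$, where $v\in C^1(\omega)$ with $\Delta v\in L^\infty_{loc}(\omega)$, $F>0$ is locally Lipschitz on $\omega$, and $r$ is a $1$-Lipschitz function on $\R^N$, positive on $\omega$ and zero elsewhere. The function $F$ measures the defect of $v$, and $r$ is the local length scale. Put $\sigma=r^2F$. The triple is \emph{admissible at level $k$} if, almost everywhere in $\omega$,
\begin{gather}
|\cD(v)-F|\leq F/2,\qquad r|\nabla v|\leq1,\qquad r|\nabla F|\leq F,\label{A1}\\
\sigma\leq e^{-k},\qquad r^2(\alpha+W)\leq k^{-4N},\qquad\sigma^4\leq r^2W.\label{A2}
\end{gather}
For $q\in(2,3)$, its \emph{cost} is
\[
\cE_q=\int_\omega r^{-q}\sigma^{\kappa},\qquad\kappa=\frac{3-q}2 .
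\]

\begin{prop}\label{step}
There is $k_0=k_0(N)$ with the following property. Let $(v,F,r)$ be admissible at an integer level $k\geq k_0$, with $\cE_q<\infty$ for all $q\in(2,3)$. Then there is a triple $(v+\psi,F',r')$, admissible at level $k+1$, such that $r'\leq r/2$ and, for all $q\in(2,3)$, one has $\psi\in W^{1,q}_0(\omega)\cap W_0^{2,q/2}(\omega)$ and
\begin{equation}\label{cost}
\cE_q'\leq C_q\,(\ln k)^Nk^{-\kappa}\,\cE_q,\qquad\int_\omega\big(|\nabla\psi|^q+|D^2\psi|^{q/2}\big)\leq C_q\,\cE_q .
\end{equation}
Moreover,
\begin{equation}\label{point}
\psi\geq-Ce^{-k},\qquad\|\psi\|_{L^1}\leq Ce^{-k}|\omega|,\qquad\sup_{B_{r(x)}(x)}\psi>k/2\quad\text{for all }x\in\omega .
\end{equation}
\end{prop}

\begin{proof}
Throughout the proof, $k$ is large depending only on $N$.

\smallskip\noindent\textbf{Step 1.} \emph{Decomposition into cubes.}
Partition $\omega$ into the maximal dyadic cubes $Q$ such that $100\diam Q\leq\inf_Qr$. Let $Q^*$ be the concentric ball of radius $20\diam Q$. By maximality, $80\diam Q\leq r\leq C\diam Q$ on $Q^*$. So the balls $Q^*$ are compactly contained in $\omega$, and each of them meets a bounded number of others. By \eqref{A1}, the functions $F$, $W$ and $\sigma$ vary by a bounded factor on $Q^*$. Let $\sigma_Q$ be the value of $\sigma$ at the center of $Q$, and set
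\[
\Lambda=|\ln\sigma_Q|\geq k,\qquad\tau=\sigma_Q\Lambda^{2N+1}.
\]
When working near $Q$ we rescale lengths so that $\diam Q=1$, and we multiply $\cD(v)$, $F$, $W$ and $\alpha$ by the square of the original diameter. This leaves $\sigma$ and the conditions \eqref{A1}, \eqref{A2} unchanged. In these units,
\begin{equation}\label{units}
r\asymp1,\qquad F\asymp\sigma_Q,\qquad|\nabla v|\leq\tfrac1{80},\qquad\sigma_Q^4\lesssim W\leq\alpha+W\leq k^{-4N}\qquad\text{on }Q^* .
\end{equation}
Let $\chi_Q\in C_c^\infty(Q^*)$ be a standard cutoff function, equal to $1$ on the concentric ball of radius $10$.

\smallskip\noindent\textbf{Step 2.} \emph{Replacing the defect by a few point masses.}
The function $f_Q=(\cD(v)-F/k)\mathbf 1_Q$ is comparable to $\sigma_Q$ on $Q$. Divide $Q$ into $k^{2N}$ equal subcubes, of side $8T\asymp k^{-2}$. We claim that there are at most $C(\ln k)^N$ distinct centers $x_i$ of subcubes, and masses $m_i$, such that
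\begin{equation}\label{quad}
m_i\geq k^{-3}\sigma_Q,\qquad\sum_im_i\asymp\sigma_Q,\qquad\Big\|\Gamma_N*\Big(f_Q-\sum_im_i\delta_{x_i}\Big)\Big\|_{C^1(\supp\nabla\chi_Q)}\lesssim k^{-2}\sigma_Q .
\end{equation}
First move the mass of $f_Q$ in each subcube to its center. This changes the potential by $O(k^{-2}\sigma_Q)$ in the norm above. Next let $j=\lceil2\log_2k\rceil$. By Carath\'eodory's theorem for convex cones, there is a non-negative measure, carried by at most $\binom{N+j}N\lesssim(\ln k)^N$ of the centers, that has the same moments up to order $j$. For $x\in\supp\nabla\chi_Q$, the functions $\Gamma_N(x-\cdot)$ and $\nabla\Gamma_N(x-\cdot)$ differ on $Q$ by $O(2^{-j})$ from their Taylor polynomials of degree $j$ at the center. So this replacement also costs $O(k^{-2}\sigma_Q)$. Finally we discard the masses smaller than $k^{-3}\sigma_Q$, whose sum is $O(k^{-2}\sigma_Q)$. This proves \eqref{quad}.

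\smallskip\noindent\textbf{Step 3.} \emph{Definition of $\psi$.}
We now build a \emph{block} at each $x_i$, omitting the index $i$ when possible. Let $\Sigma$ be the sphere of Section \ref{secdim}, with radius $T$ and center $x_i$. Define
\[
\ell=\frac{m_i}{\cH^{N-3}(\Sigma)},\qquad L=\mu\Big(\frac{1-\tau}W\Big)^{1/2}\ \text{ on }\Sigma,
\]
where the constant $\mu$ is determined by $\int_\Sigma L=m_i$. By \eqref{units} and \eqref{quad}, the assumptions of Lemma \ref{lift} hold, and
\begin{equation}\label{sizes}
k^{-3}\sigma_Q\lesssim\ell\lesssim k^{2N-6}\sigma_Q,\qquad\sigma_Q^4\leq\mu\leq\sigma_Q .
\end{equation}
In particular $\Lambda\leq|\ln\mu|\leq4\Lambda$. Let $g,J,\phi,\varrho$ be given by Proposition \ref{block} for this $\mu$, and let $\zeta,G,\Phi$ be as in Lemma \ref{lift}. We write $L$ for $L(\Pi x)$ and put
\[
\hat J=L^{-2}J(\zeta),\qquad H=k^{-2N}\ell\,\big((|\xi|+\ell)^{-3/2}-T^{-3/2}\big)_+ .
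\]
The functions $G$ and $\hat J$ are supported inside the \emph{core} $K=\{|\xi|\leq4\ell\}$. The source $H$ will absorb lower order errors. It is supported in $\overline B_{2T}(x_i)$, and \eqref{sizes} gives
\begin{equation}\label{H}
k^{-2N}\ell\,(|\xi|+\ell)^{-3/2}\leq H+Ck^{-3}\sigma_Q,\qquad H\geq\sigma_Q^{-1/3}\ \text{ on }K .
\end{equation}
By \eqref{vol}, the integral of $H$ over any ball of radius $\rho$ is at most $Ck^{-2N}\ell\rho^N(\rho+\ell)^{-3/2}$. Hence
\[
\int H\lesssim k^{-2N}m_i,\qquad\Gamma_N*H\lesssim\sigma_Q,\qquad|\nabla\Gamma_N*H|\lesssim\sigma_Q^{1/2}.
\]
We define
\[
\psi_Q=\chi_Q\,\Gamma_N*\Big(\sum_i(G_i+H_i)-f_Q\Big),\qquad\psi=\sum_Q\psi_Q .
\]
The last sum is locally finite. Clearly $\psi_Q\geq-C\sigma_Q$ and $\|\psi_Q\|_{L^1}\lesssim\sigma_Q|Q|$, which gives the first two estimates in \eqref{point}.

The source $G_i+H_i$ lies in the subcube of $x_i$. By \eqref{B1} and Lemma \ref{lift}, its mass is $(1+O(k^{-2}))m_i$. So the last estimate in \eqref{quad} remains true with $G_i+H_i$ in place of $m_i\delta_{x_i}$, and the cutoff $\chi_Q$ produces an error $O(k^{-2}\sigma_Q)$ in $\Delta\psi_Q$.

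In the pointwise formulas below, $x\in Q$, and the symbols $G,H,\Phi,\ell,\dots$ refer to the block in the subcube containing $x$. If this subcube has no block, the corresponding terms are absent. All other blocks contributing to $\psi(x)$ are at distance $\gtrsim T$ from $x$, and their total mass is $O(\sigma_Q)$. Therefore
\begin{gather}
-\Delta\psi=G+H-\cD(v)+F/k+O(k^{-2}\sigma_Q),\label{lap}\\
\psi=\Phi+O(k^{2N}\sigma_Q),\qquad\nabla\psi=\nabla\Phi+O(\sigma_Q^{1/2}).\label{psi}
\end{gather}
By \eqref{near}, \eqref{B1} and \eqref{sizes} we deduce that
\begin{equation}\label{core}
\psi=\phi(\zeta)+O(\sigma_Q\Lambda^{2N})=\phi(\zeta)+O(\tau/k)\qquad\text{on }K .
\end{equation}
Every cube contains a block and $\sup\phi\geq\Lambda\geq k$, so the third estimate in \eqref{point} follows.

\smallskip\noindent\textbf{Step 4.} \emph{The new defect.}
Let $W'=We^\psi$ and
\[
F'=F/k+H+\tau G+(1-\tau)\hat J .
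\]
This function is positive and locally Lipschitz. We claim that $\cD(v+\psi)=(1+O(1/k))F'$, which gives the first condition in \eqref{A1}. By \eqref{lap},
\[
\cD(v+\psi)=F/k+H+(G-W')+W+\alpha\psi+O(k^{-2}F).
\]
Outside the cores, $G=\hat J=0$, and $|\psi|\lesssim k^{2N}\sigma_Q+\ell/(|\xi|+\ell)\lesssim1$ by \eqref{far} and \eqref{psi}. Thus, by \eqref{units} and \eqref{H},
\[
|W-W'+\alpha\psi|\lesssim k^{-4N}|\psi|\lesssim k^{-2N}(F+H)\lesssim F'/k .
\]
On a core, $W=(1-\tau+O(\ell))L^{-2}\mu^2$ by the definition of $L$. Hence \eqref{core} gives
\begin{equation}\label{Wnew}
W'=\big(1-\tau+O(\tau/k)\big)\,L^{-2}\mu^2e^{\phi(\zeta)} .
\end{equation}
By \eqref{B2}, we have $L^{-2}\mu^2e^{\phi(\zeta)}=G-\hat J+O(\mu^2G+1)$. Since $\mu^2\leq\tau/k$, we obtain
\[
G-W'=\tau G+(1-\tau)\hat J+O(\tau G/k+1).
\]
Finally $1+W+|\alpha\psi|\lesssim\Lambda^2\leq H/k$ on the core, by \eqref{B1} and \eqref{H}. The claim follows.

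\smallskip\noindent\textbf{Step 5.} \emph{The new length scale.}
For each block let $\rho_i=\Lambda^{-2N}\ell\varrho(\zeta)$ on $\{|\xi|\leq8\ell\}$. This function is $1$-Lipschitz, because $\ell\zeta$ is $C$-Lipschitz. Define a $1$-Lipschitz function on $\R^N$ by
\[
r_i(x)=\min_{\hat x\in K_i}\big(|x-\hat x|+\rho_i(\hat x)\big).
\]
Then
\begin{equation}\label{ri}
r_i=\rho_i\text{ on }K_i,\qquad r_i\leq|\xi|+\ell,\qquad r_i\geq\rho_i\text{ if }|\xi|\leq8\ell,\qquad r_i\geq|\xi|/2\text{ if }|\xi|\geq8\ell .
\end{equation}
In the original units, let $\bar r$ be the minimum of $r/2$ and of the functions $r_i$ of all blocks of all cubes. Only cores meeting $B_{r(x)/2}(x)$ matter at a point $x$. For $x\in Q$, they belong to a bounded number of cubes, whose sizes and values of $\sigma$ are comparable to those of $Q$. In particular $\bar r>0$ in $\omega$. We claim that
\begin{equation}\label{new}
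\bar r|\nabla(v+\psi)|\lesssim1,\quad\bar r|\nabla F'|\lesssim F',\quad\bar r^2F'\lesssim\sigma/k,\quad\bar r^2(\alpha+W')\lesssim k^{-4N},\quad\bar r^6F'^4\lesssim W' .
\end{equation}
Granting this, the triple $(v+\psi,F',r')$ with $r'=c\bar r$ is admissible at level $k+1$, if $c=c(N)\leq1$ is small and $k$ is large. We check the five estimates in turn, using \eqref{B3} and \eqref{ri} throughout.

The first follows from \eqref{psi}, \eqref{near} and \eqref{far}.

For the second, \eqref{H} gives $\bar r|\nabla H|\lesssim H+F/k$. On a core, $\rho_i|\nabla G|\lesssim G+1$ and $\rho_i|\nabla\hat J|\lesssim\hat J+\mu^2G$. It remains to recall that $1\leq H$ there and that $\mu^2\leq\tau$.

For the third, $\bar r^2H\lesssim k^{-2N}\ell\lesssim\sigma/k$. On a core, $\rho_i^2\tau G\lesssim\Lambda^{-4N}\tau\lesssim\sigma/k$ and $\rho_i^2\hat J\lesssim\mu^4\lesssim\sigma/k$.

For the fourth, $W'\lesssim W$ outside the cores. On a core, \eqref{Wnew} and \eqref{B2} give $\rho_i^2W'\lesssim\Lambda^{-4N}\varrho^2(g+\mu^2)\lesssim k^{-4N}$.

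For the fifth, $W'\gtrsim W\gtrsim\sigma^4$, while $\bar r^6F^4\lesssim\sigma^4$ and $\bar r^6H^4\leq(k^{-2N}\ell)^4\lesssim\sigma^4$. On a core, \eqref{B2} gives $g\lesssim J+\mu^2e^\phi$, $J\leq e^\phi$ and $\varrho^2\mu^2e^\phi\lesssim1$. Therefore
\[
\rho_i^6(\tau G+\hat J)^4\lesssim\ell^{-2}\varrho^6\big(J^4+(\mu^2e^\phi)^4\big)\lesssim\ell^{-2}\big(\mu^{12}J+\mu^2e^\phi\big)\lesssim W' .
\]

\smallskip\noindent\textbf{Step 6.} \emph{Integral estimates.}
Apply \eqref{B4} with $\gamma=\kappa/8$. By \eqref{sizes}, each block satisfies
\begin{equation}\label{coreint}
\ell^{3-q}+\int_{|\xi|\leq8\ell}\rho_i^{-q}\leq C_q\,\Lambda^{6N}\ell^{3-q}\mu^{-\gamma}\leq C_q\,\Lambda^{8N}\sigma_Q^{3\kappa/2}\leq C_q\,\sigma_Q^{\kappa}/k .
\end{equation}
Since $q<3$, \eqref{vol} shows that the integral of $|\xi|^{-q}$ over a ball of bounded radius is at most $C_q$. With \eqref{ri} and \eqref{coreint}, each of the $O((\ln k)^N)$ relevant blocks contributes at most $C_q$ to $\int_Q\bar r^{-q}$. Hence
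\[
\int_Qr'^{-q}\leq C_q(\ln k)^N\int_Qr^{-q}.
\]
This inequality is scale invariant. As $r'^2F'\lesssim\sigma/k$, summing over $Q$ gives the first estimate in \eqref{cost}.

The gradient bound in \eqref{psi} also holds for the single term $\psi_Q$ on $Q^*$, and $|\Delta\psi_Q|\lesssim\sigma_Q+\sum_i(G_i+H_i)$. On a core we have $|\nabla\Phi|^q+G^{q/2}\lesssim\rho_i^{-q}$. By \eqref{far} and \eqref{vol},
\[
\int_{Q\setminus K}|\nabla\Phi|^q\lesssim\ell^{3-q},\qquad\int H^{q/2}\lesssim\ell^{q/2}\leq\ell^{3-q}.
\]
Summing \eqref{coreint} over the blocks of $Q$ and using the Calder\'on-Zygmund inequality, we find
\[
\int\big(|\nabla\psi_Q|^q+|D^2\psi_Q|^{q/2}\big)\leq C_q\,\sigma_Q^\kappa\leq C_q\int_Qr^{-q}\sigma^\kappa .
\]
The inequality between the two outer terms is scale invariant. Since the balls $Q^*$ have bounded overlap, $\sum_Q\psi_Q$ converges in $W^{1,q}_0(\omega)\cap W^{2,q/2}_0(\omega)$, and the second estimate in \eqref{cost} holds.
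\end{proof}

\section{Convergence to a singular solution: proof of Theorems \ref{thmKS}, \ref{thmh} and \ref{thmGel}}\label{secconv}

\begin{prop}\label{limit}
Let $(v_0,F,r)$ be admissible at a level $k_1\geq k_0$. Assume that $v_0$ is bounded and that $\cE_q<\infty$ for all $q\in(2,3)$. Then there is $\Psi$, bounded below, such that $v=v_0+\Psi$ satisfies $\cD(v)=0$ a.e.\ in $\omega$ and is essentially unbounded on every ball in $\omega$. Moreover $\|\Psi\|_{L^1}\leq Ce^{-k_1}|\omega|$ and, for all $q\in(2,3)$,
\[
\Psi\in W^{1,q}_0(\omega)\cap W^{2,q/2}_0(\omega),\qquad\int_\omega\big(|\nabla\Psi|^q+|D^2\Psi|^{q/2}\big)\leq C_q\,\cE_q .
\]
\end{prop}

\begin{proof}
Iterating Proposition \ref{step}, we obtain triples $(v_k,F_k,r_k)$ for $k\geq k_1$, with $v_{k_1}=v_0$ and $v_{k+1}=v_k+\psi_k$. Fix $q\in(2,3)$. The factor $C_q(\ln k)^Nk^{-\kappa}$ in \eqref{cost} tends to zero as $k\to\infty$. So the cost at level $k$ is at most $C_q2^{k_1-k}\cE_q$, with a new constant $C_q$. By \eqref{cost} and \eqref{point}, the series $\Psi=\sum_k\psi_k$ converges and satisfies the stated bounds. Also
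\[
\int_\omega|\cD(v_k)|^{q/2}\lesssim\int_\omega r_k^{-q}(r_k^2F_k)^{q/2}\leq\int_\omega r_k^{-q}(r_k^2F_k)^\kappa\to0 .
\]
Along a subsequence, $v_k$, $\Delta v_k$ and $\cD(v_k)$ converge almost everywhere. Hence $\cD(v)=0$.

Let $B\subset\omega$ be a ball. Since $r_k\to0$ uniformly, \eqref{point} shows that for all large $k$ we have $\psi_k>k/2$ on a non-empty open subset of $B$. All the other terms satisfy $\psi_j\geq-Ce^{-j}$. Thus $v\geq\inf v_0+k/2-C$ a.e.\ on that subset, and $v$ is essentially unbounded on $B$.
\end{proof}

In the rest of this section, $d(x)=\dist(x,\R^N\setminus\omega)$.

\begin{proof}[Proof of Theorems \ref{thmKS} and \ref{thmGel}]
For \eqref{KS} take $\alpha=1$ and $\underline v=\underline u_\lambda$. For \eqref{Gel} take $\alpha=0$ and $\underline v=\underline v_\lambda$. In both cases $-\Delta+\alpha-\lambda e^{\underline v}$ is invertible under the corresponding boundary condition. For small $t>0$ let $F_t=te^{-1/d}$ in $\omega$ and $F_t=0$ elsewhere. This function is Lipschitz. By the implicit function theorem there is $v_0^t\in C^2(\overline\Omega)$ satisfying the boundary condition and $\cD(v_0^t)=F_t$ in $\Omega$, and $v_0^t\to\underline v$ in $C^2(\overline\Omega)$ as $t\to0$.

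Let $r=cd^2$. If $c>0$ is small, independently of $t$, the triple $(v_0^t,F_t,r)$ is admissible in $\omega$ at level $k_0$. Because of the factor $e^{-1/d}$, its cost is finite and of order $t^\kappa$ for each $q\in(2,3)$. Let $\Psi^t$ be given by Proposition \ref{limit}, extended by zero, and let $v^t=v_0^t+\Psi^t$.

The function $\Psi^t$ is a limit in $W^{1,q}\cap W^{2,q/2}$ of functions with compact support in $\omega$. So it does not change the Dirichlet or the Neumann data, and $\Psi^t=\Delta\Psi^t=0$ a.e.\ outside $\omega$. Hence $\cD(v^t)=0$ a.e.\ in $\Omega$, $e^{v^t}\in L^{q/2}(\Omega)$, and $v^t$ is a weak solution with $\Sing(v^t)=\overline\omega$. Finally $v^t\to\underline v$ in $W^{1,q}(\Omega)\cap W^{2,q/2}(\Omega)$ as $t\to0$, for every $q\in(2,3)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmh}]
An $L^1$ limit of weak solutions is a supersolution, by Fatou's lemma.

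Conversely, let $v$ be a supersolution, and let $v_t$ be its image under the Neumann heat semigroup at time $t$. Taking the heat kernel as a test function and using Jensen's inequality, we get $\cD(v_t)\geq0$. Since $\cD$ is concave, the smooth function $\bar v=(1-t)v_t+t$ satisfies
\[
f:=\cD(\bar v)\geq t(1-\lambda e)>0\ \text{ in }\overline\Omega,\qquad\partial_\nu\bar v=0 .
\]
As $\bar v\to v$ in $L^1$ when $t\to0$, it suffices to approximate $\bar v$ for a fixed $t\in(0,1)$.

We take $\omega=\Omega$ and make the defect decay at the boundary. For $a>0$ let $\chi_a=\min\{1,e^{1/a-1/d}\}$, so that $\|1-\chi_a\|_{L^{2N}(\Omega)}\to0$ as $a\to0$. For small $a$, the contraction principle in the unit ball of $L^\infty(\Omega)$ gives a solution $w\in W^{2,2N}(\Omega)$ of
\[
-\Delta w+w=(1-\chi_a)\big(\lambda e^{\bar v}(e^w-1)-f\big),\qquad\partial_\nu w=0,
\]
and $w\to0$ in $C^1(\overline\Omega)$ as $a\to0$. The function $v_0=\bar v+w$ satisfies
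\[
\cD(v_0)=\chi_a\big(f-\lambda e^{\bar v}(e^w-1)\big).
\]
Thus $|\cD(v_0)-F|\leq F/2$ with $F=\chi_af$, provided $a$ is small. Given any $k_1\geq k_0$, the triple $(v_0,F,cd^2)$ is admissible at level $k_1$ if $c$ is small enough, and all its costs are finite. As in the previous proof, Proposition \ref{limit} gives a weak solution with the required regularity and with singular set $\overline\Omega$. Its $L^1$ distance from $v_0$ is at most $Ce^{-k_1}|\Omega|$. Letting $k_1\to\infty$ and $a\to0$ completes the proof.
\end{proof}

\section{Optimality of the exponent: proof of Theorem \ref{thmrig}}\label{secrig}

Let $v\in W^{1,3}(\Omega)$ be a weak solution of \eqref{KS} or \eqref{Gel}. Since $v\geq0$ and $e^v\in L^1$, we have $v\in L^p(\Omega)$ for all $p<\infty$. Let $v_M=\min\{v,M\}$. Testing the equation with $e^{v_M/2}-1$ gives
\[
\lambda\int_\Omega e^{3v_M/2}\leq\lambda\int_\Omega e^v+\int_\Omega e^{v_M/2}\big(\tfrac12|\nabla v|^2+v\big)\leq C_v\big(1+\|e^{v_M/2}\|_{L^3}\big).
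\]
Letting $M\to\infty$, we get $e^v\in L^{3/2}(\Omega)$, and so $v\in W^{2,3/2}(\Omega)$. Consequently $e^v$ and $\nabla v\otimes\nabla v$ belong to $W^{1,1}(\Omega)$. This justifies the uses of the chain and product rules below.

\begin{proof}[Proof of Theorem \ref{thmrig} (i)]
We follow the argument of \cite{FWWW}, adding the lower order term. By \cite[Corollary 3.8]{FWWW}, if a vector field $X\in W^{1,1}(B_2)\cap L^2(B_2)$ and a matrix field $\mathcal R\in L^1(B_2)$ satisfy $\dv(X\otimes X-\frac12|X|^2I-\mathcal R)=0$, then
\begin{equation}\label{fwww}
\int_{B_1}|X|^2\lesssim\|X\|_{W^{1,1}(B_2)}^2+\|\mathcal R\|_{L^1(B_2)} .
\end{equation}
For $B_{4\rho}(x_0)\subset\Omega$, let $u(x)=v(x_0+\rho x)+\ln(\lambda\rho^2)$. Then $-\Delta u=e^u+f$ in $B_4$, with $f=-\alpha\rho^2v(x_0+\rho\,\cdot)$. Set
\[
E=E(x_0,\rho)=\int_{B_4}\big(|\nabla u|^2+e^u\big)+\|f\|^2_{L^{2N}(B_4)},
\]
and suppose that $E$ is small. Write $u=w+h$, where $0\leq w\in H^1_0(B_4)$ solves $-\Delta w=e^u$. Then $-\Delta h=f$ and $h\leq u$, so standard estimates give
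\[
\|w\|_{W^{1,1}(B_4)}+\int_{B_4}we^u\lesssim E,\qquad|\nabla h|^2+e^h\lesssim E\ \text{ in }B_3 .
\]
Hence $e^u/E$ is bounded in $L\log L(B_3)$, and therefore $\|D^2w\|_{L^1(B_2)}\lesssim E$. Splitting the domain at $w=M$, we find $\int_{B_3}(e^u-e^h)\lesssim e^ME^2+E/M$ for every $M>0$. So this integral is $o(E)$ as $E\to0$. Now
\[
\dv\big(\nabla w\otimes\nabla w-\tfrac12|\nabla w|^2I\big)=-e^u\nabla w=-\nabla(e^u-e^h)+(e^u-e^h)\nabla h .
\]
By convolving the last term with $\nabla\Gamma_N$, we can write the right hand side as $\dv\mathcal R$ with $\|\mathcal R\|_{L^1(B_2)}=o(E)$. Then \eqref{fwww} gives $\int_{B_1}|\nabla w|^2=o(E)$. It follows that, for $\theta\leq1/4$,
\[
E(x_0,\theta\rho)\leq C\theta^2E+\theta^{2-N}o(E).
\]
The right hand side is at most $E/2$ if $\theta$ is fixed small and $E<\eps_N$. The condition $E(x_0,\rho)<\eps_N$ is open in $x_0$. By iteration and Morrey's Dirichlet growth theorem, it implies that $v$ is H\"older continuous near $x_0$.

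By H\"older's inequality, $E(x_0,\rho)\to0$ as $\rho\to0$ whenever
\[
\rho^{3-N}\int_{B_{4\rho}(x_0)}\big(|\nabla v|^3+e^{3v/2}\big)\to0 .
\]
Since the integrand belongs to $L^1(\Omega)$, this holds for $\cH^{N-3}$-almost every $x_0\in\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmrig} (ii)]
Assume that $x\cdot\nu\geq0$ on $\partial\Omega$. Put $w=v-\underline v_\lambda$ and $a=\lambda e^{\underline v_\lambda}$, so that $-\Delta w=a(e^w-1)$. Since $\underline v_\lambda\to0$ in $C^1(\overline\Omega)$ as $\lambda\to0$, we have $x\cdot\nabla a\leq a\leq2\lambda$ for small $\lambda$. The vector field
\[
(x\cdot\nabla w)\nabla w-\tfrac12|\nabla w|^2x+a(e^w-1-w)x
\]
belongs to $W^{1,1}(\Omega)$, and its normal trace is $\frac12|\partial_\nu w|^2\,x\cdot\nu\geq0$. The divergence theorem gives
\[
\frac{N-2}2\int_\Omega|\nabla w|^2\leq(N+1)\int_\Omega a(e^w-1-w).
\]
For all $t\in\R$ one has $(N+1)(e^t-1-t)\leq\frac{N-2}4\,t(e^t-1)+Ct^2$. Moreover $\int_\Omega aw(e^w-1)=\int_\Omega|\nabla w|^2$. Therefore $\int_\Omega|\nabla w|^2\leq C\lambda\int_\Omega w^2$, and $w=0$ for small $\lambda$ by Poincar\'e's inequality.
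\end{proof}

\end{document}
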